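\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{notation}{Notation}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\balpha}{{\boldsymbol\alpha}}
\newcommand{\bbeta}{{\boldsymbol\beta}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\LCS}{\operatorname{LCS}}
\newcommand{\ED}{\operatorname{ED}}

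\title[Decoding RS Codes from Insertions and Deletions]{Decoding Reed--Solomon Codes from Insertions and Deletions up to Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reed--Solomon (RS) codes of constant rate can correct a constant fraction of insertions and deletions. The known efficient decoders, however, handle only $O(n/k)$ such errors in a code of length $n$ and dimension $k$, which at constant rate is a bounded number. We show that the RS code of rate $R$ with evaluation points $0,1,\dots,n-1$ in a prime field can be list decoded from $(1-R-\varepsilon)n$ deletions together with any linear number of insertions. This radius is optimal up to $\varepsilon$. The algorithm is deterministic and, over fields of polynomial size, runs in quasi-polynomial time. For $k\le n^{1-c}$ we obtain a polynomial-time algorithm for every fixed fraction of errors below $1$. For cyclic RS codes over arbitrary finite fields, we list decode a constant fraction of errors at every rate below $1$ in quasi-polynomial time. Finally, we give a randomized construction of RS codes over fields of linear size that approach the half-Singleton bound and can be uniquely decoded in quasi-polynomial time.
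\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A deletion removes a symbol from a word, and an insertion adds a symbol at an arbitrary place. After a few such errors (insdel errors, for short), the receiver no longer knows which coordinate a given symbol came from. This is a serious obstacle for algebraic codes, whose decoders start by pairing each received symbol with its evaluation point. We address it for the following family.

\begin{definition}[Reed--Solomon code]
Let $\balpha=(\alpha_1,\dots,\alpha_n)$ be a vector of distinct elements of $\F_q$, and write $f(\balpha):=(f(\alpha_1),\dots,f(\alpha_n))$. For $1\le k<n$, the \emph{Reed--Solomon (RS) code} with evaluation vector $\balpha$ and rate $R=k/n$ is
\[
\RS_{n,k}(\balpha):=\{f(\balpha): f\in\F_q[X]_{<k}\}.
\]
\end{definition}

The insdel distance of RS codes is by now fairly well understood. Suitable evaluation vectors make it as large as a linear code permits~\cite{CST,CGLZ}, and Beelen, Con, Gruica, Montanucci and Yaakobi~\cite{BCGMY} showed how strongly it depends on the order of the points. Much less is known about decoding. To our knowledge, the literature contains no polynomial-time or quasi-polynomial-time decoder for any RS code of constant rate and a constant fraction of insdel errors.

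In this paper we give quasi-polynomial-time decoders that reach the information-theoretic limit, both for list decoding and for unique decoding. The codes are ordinary RS codes: we attach no indices or markers, and we do not pass to a subcode.

\subsection{Previous Work}

\paragraph{\textit{Non-linear insdel codes}}
The subject goes back to Levenshtein~\cite{Lev}. Over large alphabets, Haeupler and Shahrasbi~\cite{HS} approached the Singleton bound efficiently by attaching a synchronization symbol to every coordinate. By the same method, Haeupler, Shahrasbi and Sudan~\cite{HSS} built codes of rate $1-\delta-\varepsilon$ that are list decodable from $\delta n$ deletions and any fixed linear number of insertions. The list-decoding capacity over large alphabets is therefore $1-\delta$.

\paragraph{\textit{Linear insdel codes and RS codes}}
By the \emph{half-Singleton bound}~\cite{CGHL}, a linear code that corrects $\delta n$ insdel errors has rate at most $(1-\delta)/2+o(1)$. The explicit, efficiently decodable linear codes of~\cite{GCY} have rate $1/2-2\sqrt\delta-\varepsilon$. Con, Shpilka and Tamo~\cite{CST} showed that RS codes over fields of size $n^{O(k)}$ attain the bound. Con, Guo, Li and Zhang~\cite{CGLZ} showed that random RS codes over fields of size $n+2^{\mathrm{poly}(1/\varepsilon)}k$ correct $(1-\varepsilon)n-2k+1$ errors; see~\cite{VHT} for an extension to algebraic geometry codes. For full-length codes ($n=q$), Beelen et al.~\cite{BCGMY} proved that some ordering corrects $q/(10k)$ errors when $q\ge 10ek^3e^{6k}$. Liu, Tang and Zhou~\cite{LTZ} improved this to $q-O(\sqrt{kq})$ errors for $k=o(q/\log^2q)$. These results on RS codes are combinatorial.

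\paragraph{\textit{Decoding RS codes}}
Insdel decoders for $k=2$ are given in~\cite{Sin,FKZ}. For general $k$, Banerjee, Con, Wachter-Zeh and Yaakobi~\cite{BCWY} reduce the correction of $\tau$ insdel errors to list recovery with $2\tau+1$ candidates per coordinate. This gives a polynomial-time list decoder when $\tau k=O(n)$.

In the Hamming metric, the interpolation method of Guruswami and Sudan~\cite{GS} was extended to several correlated polynomials in~\cite{PV}, and to shifts of one polynomial by Guruswami and Rudra~\cite{GR}. Guruswami, Umans and Vadhan~\cite{GUV} used a growing number of variables to handle very large input lists. Recently, Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} list decoded RS codes over prime fields up to capacity in the Hamming metric (see also~\cite{Jer}). They interpolate with \emph{hidden derivatives}, that is, with variables for derivatives of the message that the decoder never sees. Our algorithms build on all of these ideas.

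\subsection{Our Contribution}

We study two questions.

\begin{question}
Can an RS code of constant rate be list decoded quickly from a constant fraction of insdel errors, and how large can the fraction be?
\end{question}

Our main theorem shows that one can reach capacity, and that it is enough to list the evaluation points in increasing order.

\begin{restatable}{theorem}{capacity}\label{thm:capacity}
Fix $\varepsilon\in(0,1)$ and an integer $C\ge1$. Let $p$ be a prime and let $0\le\alpha_1<\dots<\alpha_n<\min\{p,Cn\}$ be integers, viewed in $\F_p$. There is a deterministic algorithm that, given $k<n$ and a word $\by$ over $\F_p$ of length at most $Cn$, finds all $f\in\F_p[X]_{<k}$ with
\[
\LCS(f(\balpha),\by)\ge k+\varepsilon n
\]
in time $p^{O(\log^2n)}$.
\end{restatable}

Here $\LCS$ is the length of a longest common subsequence. Thus $\RS_{n,k}(0,1,\dots,n-1)$, including the full-length code with $n=p$, can be list decoded from $(1-R-\varepsilon)n$ deletions together with $(C-1)n$ insertions. The threshold cannot be lowered to $k-\varepsilon n$, since at least $p^{\varepsilon n}$ codewords begin with any given $\lfloor k-\varepsilon n\rfloor$ symbols.

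If one does not insist on the optimal radius, the algorithm becomes faster and works in every characteristic. We call $\balpha$ \emph{standard} if either
\begin{itemize}
\item $q$ is prime, $n\le q$ and $\balpha=(0,1,\dots,n-1)$, or
\item $\gamma$ is a primitive element of $\F_q$, $n\le q-1$ and $\balpha=(1,\gamma,\dots,\gamma^{n-1})$.
\end{itemize}
The second case with $n=q-1$ gives the classical cyclic RS codes.

\begin{restatable}{theorem}{faster}\label{thm:faster}
Let $\balpha\in\F_q^n$ be standard. There are deterministic algorithms for the following tasks.
\begin{enumerate}
\item[(a)] For all $\varepsilon\in(0,1)$ and $C\ge1$ there is $R_0>0$ such that, if $k\le R_0n$ and $|\by|\le Cn$, all $f\in\F_q[X]_{<k}$ with $\LCS(f(\balpha),\by)\ge\varepsilon n$ can be found in time $q^{O(\log n/\log(n/k))}$. For $k\le n^{1-c}$ with fixed $c>0$, this time is $q^{O(1)}$.
\item[(b)] For every $R\in(0,1)$ there is $\delta>0$ such that, if $k\le Rn$, all codewords of $\RS_{n,k}(\balpha)$ within $\delta n$ insdel errors of $\by$ can be found in time $q^{O(\log n)}$.
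\end{enumerate}
\end{restatable}

For a constant fraction of errors, part (a) raises the dimension that can be handled in polynomial time from $O(1)$ to $n^{1-c}$.

Standard vectors are the worst ones for unique decoding. Up to affine equivalence and an extra evaluation point $0$, they are exactly the full-length orderings for which the $2$-dimensional code cannot correct one insdel error~\cite{BCGMY}. The shift symmetry behind that failure is what our list decoder uses. This raises a second question.

\begin{question}
Can an RS code have nearly optimal insdel distance and a fast decoder at the same time?
\end{question}

Theorem~\ref{thm:capacity} leaves enough freedom in the choice of points to destroy the symmetry.

\begin{restatable}{theorem}{uniquedec}\label{thm:unique}
Fix $\varepsilon\in(0,1)$ and let $w=\lceil2^{30/\varepsilon}\rceil$.
\begin{enumerate}
\item[(a)] Let $k<n$, let $p\ge wn$ be prime, and choose $\alpha_i\in\{w(i-1),\dots,wi-1\}$ uniformly and independently for $i\in[n]$. With probability at least $1-2^{-n}$, the code $\RS_{n,k}(\balpha)$ corrects any $\tau\le(1-\varepsilon)n-2k$ insdel errors.
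\item[(b)] For every sufficiently large prime $p$ and every $k\le\varepsilon p/(2w)$, there is an ordering $\bbeta$ of $\F_p$ such that $\RS_{p,k}(\bbeta)$ corrects any $\tau\le(1-7\varepsilon)p$ insdel errors. It can be sampled efficiently with failure probability $2^{-\Omega(p)}$.
\end{enumerate}
In both cases the errors can be corrected deterministically in time $p^{O(\log^2p)}$. If $k\le N^{1-c}$, where $N$ is the block length and $c>0$ is fixed, they can be corrected in time $p^{O(1)}$.
\end{restatable}

We outline the proof of Theorem~\ref{thm:capacity}. A single coordinate of the codeword can be matched to $\Theta(n)$ symbols of $\by$, which is too many for list recovery. A window of $s\approx\log n$ consecutive coordinates, however, typically has only $n2^{O(s)}=2^{O(s)}$ possible matchings. That is a constant number per coordinate.

We therefore interpolate with one block of variables for each of $f(X),\dots,f(X+s-1)$. Using hidden derivatives, we arrange that within a block all but an $\eta$ fraction of a suitable basis vanishes to high order at a matched coordinate, where $\eta$ is an arbitrarily small constant. In the tensor product of the $s$ blocks, one matching then costs only a $2^{O(s)}\eta^{\Omega(s)}$ fraction of the degrees of freedom. Hence we can impose the conditions for all matchings at once.

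The outcome is a nonlinear equation that involves both shifts and derivatives of $f$. The root-finding algorithms for folded RS codes~\cite{GR} and multiplicity codes~\cite{Kop} each handle only one of the two. We solve the equation by expanding at infinity.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $|\by|$ for the length of a word, and $\log$ has base $2$. Implicit constants may depend on the parameters that a statement fixes. For bounded $n$ all our decoding problems can be solved by exhaustive search in time $q^{O(1)}$. When analyzing algorithms, we therefore assume that $n$ is large and that $\by$ is nonempty.

\begin{definition}
An \emph{alignment} of size $\ell$ is a sequence of pairs $(i_1,j_1),\dots,(i_\ell,j_\ell)$, called \emph{matches}, with $i_1<\dots<i_\ell$ and $j_1<\dots<j_\ell$. It \emph{aligns} words $\bc$ and $\by$ if $c_{i_u}=y_{j_u}$ for all $u$. The largest size of such an alignment is $\LCS(\bc,\by)$. The least number of insdel errors that turn $\bc$ into $\by$ is
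\[
\ED(\bc,\by)=|\bc|+|\by|-2\LCS(\bc,\by).
\]
\end{definition}

Both quantities can be computed in polynomial time, so a list decoder only needs to find a superset of the list. If $|\bc|=n$ and $\ED(\bc,\by)\le\tau$, then $|\by|\le n+\tau$ and $\LCS(\bc,\by)\ge n-\tau$. A code of length $n$ corrects $\tau$ insdel errors exactly when $\LCS(\bc,\bc')<n-\tau$ for all distinct codewords $\bc,\bc'$.

The \emph{Hasse derivatives} $h^{[j]}$ of a polynomial $h$ are defined by
\begin{equation}\label{eq:taylor}
h(X+T)=\sum_{j\ge0}h^{[j]}(X)T^j.
\end{equation}

\begin{notation}
For a standard vector $\balpha$, put $\sigma(X)=X+1$ in the first case and $\sigma(X)=\gamma X$ in the second, so that $\alpha_{i+1}=\sigma(\alpha_i)$. Write $f_t:=f\circ\sigma^t$. If $Q$ is a polynomial in variables $Y_{t,j}$ with $0\le t<s$ and $0\le j\le d$, then $Q_f\in\F_q[X]$ denotes the result of substituting $Y_{t,j}=f_t^{[j]}(X)$.
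\end{notation}

For $d=0$, the equation $Q_f=0$ is solved by an argument of Guruswami and Rudra~\cite{GR}, which we recall.

\begin{lemma}\label{lem:frobenius}
Let $\balpha$ be standard, $k<n$ and $d=0$. If $Q\ne0$ has degree less than $q$ in each variable, then all $f\in\F_q[X]_{<k}$ with $Q_f=0$ can be found deterministically in time $q^{O(s)}$.
\end{lemma}

\begin{proof}
Let $\xi$ be a root of $X^q-X-1$ in the first case and of $X^{q-1}-\gamma$ in the second. Then $\xi^{q^t}=\sigma^t(\xi)$ for all $t$. So $\xi$ has degree $q$, respectively $q-1$, over $\F_q$, and $f(\xi)$ determines $f$. Since $f_t(\xi)=f(\xi)^{q^t}$, the element $f(\xi)$ is a root of $Q(U,U^q,\dots,U^{q^{s-1}})$. Distinct monomials of $Q$ give distinct powers of $U$, so this polynomial is nonzero, and its degree is less than $q^s$. Berlekamp's algorithm~\cite{Ber} finds its roots in $\F_q(\xi)$ deterministically, in time polynomial in the degree, the characteristic and $\log|\F_q(\xi)|$.
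\end{proof}

\section{List Decoding up to Capacity}

In this section we prove Theorem~\ref{thm:capacity}. The first three subsections produce an equation that every polynomial in the list satisfies, and they apply over any finite field. The fourth solves this equation over prime fields.

\subsection{Windows and Patterns}

Fix positive integers $s\le n$ and $B$. For $a\in[n-s+1]$, \emph{window $a$} is the set of positions $\{a,\dots,a+s-1\}$.

\begin{definition}
A \emph{pattern} is a pair $(P,\bv)$ with $P\subseteq\{0,\dots,s-1\}$ and $\bv=(v_t)_{t\in P}\in\F_q^P$. It \emph{fits} $\bc\in\F_q^n$ at $a$ if $c_{a+t}=v_t$ for all $t\in P$. It is \emph{admissible} for $\by$ if $\bv$, read in order, is a subsequence of some $Bs$ or fewer consecutive symbols of $\by$.
\end{definition}

There are at most $|\by|\,2^{(B+1)s}$ admissible patterns, and they include the empty one. They account for almost all of any alignment.

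\begin{lemma}\label{lem:windows}
For every $\bc\in\F_q^n$ there are admissible patterns $(P_a,\bv_a)$, $a\in[n-s+1]$, such that $(P_a,\bv_a)$ fits $\bc$ at $a$ and
\[
\sum_a|P_a|\ge s\left(\LCS(\bc,\by)-2s-\frac{|\by|}{B}\right).
\]
\end{lemma}

\begin{proof}
Take a largest alignment $(i_u,j_u)_{u\in[\ell]}$ of $\bc$ and $\by$. Let $(P_a,\bv_a)$ record the matched positions in window $a$ and their values. All but at most $2s$ positions lie in exactly $s$ windows, so $\sum_a|P_a|\ge s(\ell-2s)$.

Define the span of a window as the sum of $j_{u+1}-j_u$ over all $u$ such that the window contains both $i_u$ and $i_{u+1}$. Each difference is counted in at most $s$ windows, so the spans add up to at most $s|\by|$. Hence at most $|\by|/B$ windows have span $Bs$ or more. Replacing their patterns by the empty one lowers $\sum_a|P_a|$ by at most $s|\by|/B$. The patterns of all other windows are admissible.
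\end{proof}

\subsection{Interpolating through All Patterns}

We first isolate what we need from one block of variables. For a subspace $V\subseteq\F_q[Y_0,\dots,Y_d]$, let $V[Z]$ be the set of polynomials in $Z$ with coefficients in $V$. It is a free $\F_q[Z]$-module of rank $\dim V$.

\begin{definition}
An element $G\in V[Z]$ \emph{vanishes to order $m$ at} $v\in\F_q$ if
\[
Z^m\mid G\bigl(Z,h(Z),h^{[1]}(Z),\dots,h^{[d]}(Z)\bigr)\quad\text{for all }h\in\F_q[Z]\text{ with }h(0)=v.
\]
Let $D,m$ be positive integers and $\eta\in(0,1)$. A nonzero space $V$ of polynomials of total degree at most $D$ is a \emph{$(D,m,\eta)$-space} if, for every $v\in\F_q$, the module $V[Z]$ has a basis $\mathcal B_v$ in which all but at most an $\eta$ fraction of the elements vanish to order $m$ at $v$.
\end{definition}

\begin{example}\label{ex:simple}
For $d=0$, the polynomials of degree at most $D$ in $Y_0$ form a $(D,1,\frac1{D+1})$-space. Indeed, take $\mathcal B_v=\{(Y_0-v)^i:0\le i\le D\}$.
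\end{example}

Let $V^{\otimes s}$ be the span of the products $\prod_{t<s}G_t(Y_{t,0},\dots,Y_{t,d})$ with $G_t\in V$. It has dimension $(\dim V)^s$, and its elements have total degree at most $sD$.

\begin{proposition}\label{prop:interpolation}
Let $\balpha$ be standard, $|\by|\le Cn$, $\zeta\in(0,1)$ and $B=\lceil C/\zeta\rceil$. Let $V$ be a $(D,m,\eta)$-space and let $s$ be a positive integer with
\begin{equation}\label{eq:condition}
2s\le\zeta n\qquad\text{and}\qquad Cn\cdot2^{(B+2)s}\cdot ms\cdot\eta^{\zeta s}<1.
\end{equation}
Then there is a nonzero $Q\in V^{\otimes s}$ such that $Q_f=0$ for every $f\in\F_q[X]_{<k}$ with
\[
\LCS(f(\balpha),\by)\ge\frac Dm\,k+3\zeta n.
\]
Given the bases $\mathcal B_v$, one can compute $Q$ in time polynomial in $q$, $m$, $2^{Bs}$ and $(\dim V)^s$.
\end{proposition}

\begin{proof}
Fix an admissible pattern $(P,\bv)$. In the $t$-th block of variables, use the basis $\mathcal B_{v_t}$ if $t\in P$ and any basis of $V$ otherwise. The products $G=\prod_tG_t$ of one basis element from each block form an $\F_q[Z]$-basis of $V^{\otimes s}[Z]$. So every $Q\in V^{\otimes s}$ has a unique expansion
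\begin{equation}\label{eq:expansion}
Q=\sum_Gc_G(Z)\,G,
\end{equation}
where $c_G\in\F_q[Z]$ depends $\F_q$-linearly on $Q$.

Call $G$ \emph{exceptional} if, for more than $\zeta s$ indices $t\in P$, the factor $G_t$ does not vanish to order $m$ at $v_t$. The factors of a uniformly random $G$ are independent. By a union bound over the set of such indices, at most a $2^s\eta^{\zeta s}$ fraction of the products are exceptional. We require that
\begin{equation}\label{eq:constraints}
Z^{ms}\mid c_G(Z)\quad\text{for every exceptional }G.
\end{equation}
These are at most $ms\,2^s\eta^{\zeta s}(\dim V)^s$ homogeneous linear conditions on $Q$. There are at most $Cn2^{(B+1)s}$ admissible patterns, so by~\eqref{eq:condition} some $Q\ne0$ satisfies the conditions for all of them. The conditions can be read off from the Kronecker products of the inverse basis matrices modulo $Z^{ms}$. Gaussian elimination then finds $Q$ in the stated time.

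\begin{claim}\label{cl:order}
If an admissible pattern $(P,\bv)$ fits $f(\balpha)$ at $a$, then $Q_f$ vanishes at $\alpha_a$ with multiplicity at least $m(|P|-\zeta s)$.
\end{claim}

\begin{proof}[Proof of the claim]
Put $h_t(Z)=f_t(\alpha_a+Z)$. Then $h_t^{[j]}(Z)=f_t^{[j]}(\alpha_a+Z)$, and $h_t(0)=f(\alpha_{a+t})=v_t$ for $t\in P$. Substitute $Y_{t,j}=h_t^{[j]}(Z)$ in~\eqref{eq:expansion}. The left side becomes $Q_f(\alpha_a+Z)$. On the right, every exceptional term is divisible by $Z^{ms}$. Every other term has at least $|P|-\zeta s$ factors that are divisible by $Z^m$.
\end{proof}

Now let $f$ be as in the proposition and take the patterns of Lemma~\ref{lem:windows} for $\bc=f(\balpha)$. By Claim~\ref{cl:order}, the multiplicities of $Q_f$ at the distinct points $\alpha_a$ add up to at least
\[
m\sum_a(|P_a|-\zeta s)\ge ms\bigl(\LCS(f(\balpha),\by)-3\zeta n\bigr)\ge sDk.
\]
Since $\deg Q_f\le sD(k-1)$, it follows that $Q_f=0$.
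\end{proof}

\subsection{Spaces with Nearly Optimal Vanishing}

To reach capacity we need $D/m$ close to $1$ and $\eta$ close to $0$ at the same time. The monomials, the substitution and the lattice-point count in the next proof are, up to small changes, those of Brakensiek et al.~\cite[Section~3]{BCPZZ}. We add the passage from their rank bound to a basis, which is the form that can be tensored.

\begin{lemma}\label{lem:space}
For all $\zeta,\eta\in(0,1)$ there are integers $d,D,m$ with $D\le(1+\zeta)m$, and a set of monomials in $Y_0,\dots,Y_d$ whose span is a $(D,m,\eta)$-space over every finite field $\F_q$. The bases $\mathcal B_v$ can be computed in time $q^{O(1)}$.
\end{lemma}

\begin{proof}
Put $\theta=\zeta/10$ and $S_d=\sum_{j=1}^d1/j$. We choose $d$ first and then a large integer $u$. All $o(1)$ terms refer to $u\to\infty$ with $d$ fixed. Let $W=(1+\theta)ud/S_d$, and let $V$ be spanned by the monomials $Y_0^{e_0}\cdots Y_d^{e_d}$ with
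\[
e_0\le\theta u,\qquad\sum_{j=1}^dje_j\le W,\qquad\sum_{j=1}^de_j\le(1+\theta)^2u.
\]
Their total degree is at most $D:=\lfloor(1+4\theta)u\rfloor$. With $m:=\lceil(1-\theta)u\rceil$ we have $D\le(1+\zeta)m$.

\emph{The dimension of $V$.} Let $\Lambda(x)$ be the number of integer points in the simplex $\{e\in\mathbb R_{\ge0}^d:\sum_jje_j\le x\}$. For a uniformly random real point of this simplex with $x=W$, each $je_j$ has mean $W/(d+1)$. Hence $\sum_je_j$ has mean $WS_d/(d+1)\le(1+\theta)u$. By Markov's inequality, the condition $\sum_je_j\le(1+\theta)^2u$ holds on at least a $\theta/(1+\theta)\ge\theta/2$ fraction of the volume. Both regions are dilates by $u$ of fixed polytopes, so their numbers of integer points are asymptotic to their volumes. Thus
\begin{equation}\label{eq:dimV}
\dim V\ge(1-o(1))\,\frac{\theta^2u}{2}\,\Lambda(W).
\end{equation}
For the same reason, and since $S_d\le1+\ln d$,
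\begin{equation}\label{eq:growth}
\frac{\Lambda(W+u)}{\Lambda(W)}=(1+o(1))\Bigl(1+\frac uW\Bigr)^d\le(1+o(1))\exp\Bigl(\frac{S_d}{1+\theta}\Bigr)\le(3+o(1))\,d^{1/(1+\theta)}.
\end{equation}

\emph{A rank bound.} Fix $v\in\F_q$. With a new variable $E$, let $\Phi$ be the substitution
\[
Y_0\mapsto v-\sum_{j=1}^d(-Z)^jY_j+Z^{d+1}E,
\]
which fixes $Z,Y_1,\dots,Y_d$. If $h(0)=v$, then~\eqref{eq:taylor} with $X=Z$ and $T=-Z$ shows that $h=v-\sum_{j=1}^d(-Z)^jh^{[j]}+Z^{d+1}E_h$ for some polynomial $E_h$. Therefore $G$ vanishes to order $m$ at $v$ whenever $Z^m\mid\Phi(G)$.

Let $K=\{G\in V[Z]:Z^u\mid\Phi(G)\}$. Under $\Phi$, each new factor $Y_j$ comes with $Z^j$, and each factor $E$ comes with $Z^{d+1}$. So modulo $Z^u$, the image of $V[Z]$ lies in the span of the monomials $Z^iE^bY_1^{e_1}\cdots Y_d^{e_d}$ with $i<u$, $b<u/(d+1)$ and $\sum_jje_j\le W+u$. By~\eqref{eq:dimV} and~\eqref{eq:growth},
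\[
\dim_{\F_q}(V[Z]/K)\le u\Bigl(\frac u{d+1}+1\Bigr)\Lambda(W+u)\le(1+o(1))\,\frac{6\,d^{1/(1+\theta)}}{\theta^2(d+1)}\;u\dim V.
\]
Choose $d$, and then $u$, so large that this is at most $\eta\theta u\dim V$. These choices do not depend on $q$ or $v$.

\emph{The basis.} The submodule $K$ contains $Z^uV[Z]$. By the Smith normal form, $V[Z]$ has a basis $(G_i)$ such that $(Z^{\nu_i}G_i)$ is a basis of $K$, where $0\le\nu_i\le u$. We have $\sum_i\nu_i=\dim_{\F_q}(V[Z]/K)$, so $\nu_i>\theta u$ for at most $\eta\dim V$ indices $i$. For every other index, $Z^{u-\nu_i}\mid\Phi(G_i)$ and $u-\nu_i\ge m$. So we may take $\mathcal B_v=(G_i)$. For each $v$, this is a computation with matrices of constant size and degree.
\end{proof}

\subsection{Solving Equations with Shifts and Derivatives}

We determine the coefficients of $f$ from the highest to the lowest. This is a version of the Newton polygon method, used for algebraic equations in~\cite{RR} and for differential and $q$-difference equations in~\cite{GrS,CF}. The main task is to show that the search rarely branches.

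\begin{proposition}\label{prop:roots}
Let $p$ be prime, $\sigma(X)=X+1$, $k\le p$ and $r=s(d+1)\le p$. Let $Q$ be a nonzero polynomial over $\F_p$ in the $r$ variables $Y_{t,j}$, of total degree at most $\Delta$, where $1\le\Delta<p$. Then all $f\in\F_p[X]_{<k}$ with $Q_f=0$ can be found deterministically in time $p^{O(\Delta r)}$.
\end{proposition}

\begin{proof}
\emph{A change of variables.} Let $J(f)$ be the vector with entries $f^{[j]}(X+t)$, so that $Q_f=Q(J(f))$. By~\eqref{eq:taylor},
\[
f^{[j]}(X+t)=\sum_{i\ge j}\binom ijt^{i-j}f^{[i]}(X).
\]
Let $A$ be the $r\times r$ matrix of the coefficients with $0\le i<r$ in these identities. It maps the coefficient vector of a polynomial of degree less than $r$ to its Hasse derivatives of orders $0,\dots,d$ at the points $0,\dots,s-1$. A nonzero polynomial of degree less than $r$ cannot have $s$ zeros of multiplicity $d+1$, so $A$ is invertible. The $i$-th entry of $A^{-1}J(f)$ is then $f^{[i]}$ plus an $\F_p$-linear combination of the $f^{[i']}$ with $i'\ge r$.

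Define a linear map $\Psi$ by $\Psi(f)_i=X^i\,(A^{-1}J(f))_i$ for $0\le i<r$. For $0\le e<k$ we get
\begin{equation}\label{eq:Psi}
\Psi(X^e)=X^e\bigl(\bb_e+X^{-1}\bz_e\bigr),\qquad\text{where }\bb_e=\Bigl(\tbinom e0,\dots,\tbinom e{r-1}\Bigr)\text{ and }\bz_e\in\F_p[X^{-1}]^r.
\end{equation}
With new variables $\bU=(U_0,\dots,U_{r-1})$, put $F(X,\bU)=Q\bigl(A\cdot(X^{-i}U_i)_{i<r}\bigr)$. This is a nonzero element of $\F_p[X,X^{-1}][\bU]$ of degree at most $\Delta$ in $\bU$, and $Q_f=F(X,\Psi(f))$.

\emph{The search tree.} A node at level $e\in\{-1,\dots,k-1\}$ is a pair $(g,e)$, where $g$ is a linear combination of $X^{e+1},\dots,X^{k-1}$. The root is $(0,k-1)$. For $e\ge0$, the children of $(g,e)$ are the nodes $(g+cX^e,e-1)$ with $c\in\F_p$. To each node we attach
\[
F_{g,e}(X,\bU):=F\bigl(X,\Psi(g)+X^e\bU\bigr).
\]
This is nonzero because the substitution is invertible. The \emph{initial form} $I_{g,e}\in\F_p[\bU]$ is the coefficient of the highest power of $X$ in $F_{g,e}$. The \emph{degree} of the node is the total degree of $I_{g,e}$, and its \emph{top part} is the homogeneous component of $I_{g,e}$ of that degree.

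\begin{claim}\label{cl:monotone}
Let $(g,e)$ with $e\ge0$ have degree $\mu$ and top part $T$. Then every child has degree at most $\mu$. If the child $(g+cX^e,e-1)$ has degree $\mu$, then its top part is also $T$, and $I_{g,e}(c\bb_e+\bU)=T(\bU)$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $X^\kappa$ be the highest power of $X$ in $F_{g,e}$, and write
\[
F_{g,e}(X,c\bb_e+\bU)=\sum_{i,j\ge0}X^{\kappa-i}H_{i,j}(\bU),
\]
with $H_{i,j}$ homogeneous of degree $j$. Then $\sum_jH_{0,j}=I_{g,e}(c\bb_e+\bU)$, so $H_{0,\mu}=T$. By~\eqref{eq:Psi},
\[
F_{g+cX^e,e-1}=F_{g,e}\bigl(X,c\bb_e+X^{-1}(c\bz_e+\bU)\bigr)=\sum_{i,j}X^{\kappa-i-j}H_{i,j}(c\bz_e+\bU).
\]
Let $\lambda=\min\{i+j:H_{i,j}\ne0\}$, so that $\lambda\le\mu$, and let $\bz\in\F_p^r$ be the constant term of $\bz_e$. No power of $X$ above $X^{\kappa-\lambda}$ occurs in the last sum. The coefficient of $X^{\kappa-\lambda}$ is
\[
\sum_{i+j=\lambda}H_{i,j}(c\bz+\bU).
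\]
Its nonzero summands have distinct degrees, so it is nonzero and is the initial form of the child. Its degree is at most $\lambda\le\mu$. If the degree equals $\mu$, then $\lambda=\mu$ and the top part is $H_{0,\mu}=T$. In that case $H_{0,j}=0$ for $j<\mu$, which gives the last assertion.
\end{proof}

\begin{claim}\label{cl:branching}
Let $T\ne0$ be homogeneous of degree $\mu$, where $1\le\mu<p$. There are at most $r-1$ levels at which a node with top part $T$ can have two children of degree $\mu$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that this happens at level $e$, with coefficients $c\ne c'$. Claim~\ref{cl:monotone} gives $T(\bU+(c'-c)\bb_e)=T(\bU)$. Comparing the components of degree $\mu-1$, we obtain
\[
\sum_{i<r}\binom ei\frac{\partial T}{\partial U_i}=0.
\]
Since $1\le\mu<p$, some partial derivative of $T$ is nonzero. Fix a monomial that occurs in it, and let $a_i$ be the coefficient of that monomial in $\partial T/\partial U_i$. The $a_i$ depend only on $T$, are not all zero, and satisfy $\sum_ia_i\binom ei=0$. For $i<r\le p$, the function $\binom ei$ is a polynomial in $e$ of degree exactly $i$ over $\F_p$. So $e$ is a root of a fixed nonzero polynomial of degree less than $r$. The claim follows because the levels $0,\dots,k-1$ are distinct modulo $p$.
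\end{proof}

\emph{Counting nodes.} Call a node \emph{live} if its degree is positive. If $Q_f=0$, then $F_{f,-1}(X,\mathbf0)=0$. The nonzero polynomial $I_{f,-1}$ then vanishes at $\mathbf0$, so the leaf $(f,-1)$ is live. By Claim~\ref{cl:monotone}, the ancestors of a live node are live. It therefore suffices to explore the live nodes from the root and to test the live leaves.

Call an edge \emph{forced} if its child is the only child that has the same degree as the parent. Consider the path from the root to a live node. The degree drops along at most $\Delta-1$ of its edges. For each $\mu\in[\Delta]$, the nodes of degree $\mu$ on the path are consecutive and have the same top part. By Claim~\ref{cl:branching}, at most $r-1$ edges between them are not forced. So fewer than $\Delta r$ edges of the path are not forced.

A path of given length is determined by the pairs $(e,c)$ of its non-forced edges. Hence each level has at most $(kp+1)^{\Delta r}$ live nodes. Each node has at most $p$ children, and an initial form can be computed in time $p^{O(r)}$ by direct expansion. This gives the running time.
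\end{proof}

\subsection{The Decoder}

We can now prove the main theorem, which we restate.

\capacity*

\begin{algorithm}[ht]
\caption{List decoding $\RS_{n,k}(0,1,\dots,n-1)$}\label{alg:decoder}
\begin{algorithmic}[1]
\REQUIRE A word $\by$ of length at most $Cn$.
\STATE List the patterns that are admissible for $\by$, with $s=\lceil\log n\rceil$.
\STATE Find a nonzero $Q\in V^{\otimes s}$ that satisfies~\eqref{eq:constraints} for all of them.
\STATE Find all $f\in\F_p[X]_{<k}$ with $Q_f=0$, using Proposition~\ref{prop:roots}.
\STATE Output those with $\LCS(f(\balpha),\by)\ge k+\varepsilon n$.
\end{algorithmic}
\end{algorithm}

\begin{proof}
First let $\balpha=(0,1,\dots,n-1)$. Put
\[
\zeta=\varepsilon/4,\qquad B=\lceil C/\zeta\rceil,\qquad\eta=2^{-(B+4)/\zeta},\qquad s=\lceil\log n\rceil.
\]
Take $V$ from Lemma~\ref{lem:space} and run Algorithm~\ref{alg:decoder}. The numbers $d$, $D$, $m$ and $\dim V$ are constants. The second expression in~\eqref{eq:condition} equals $Cn\,ms\,2^{-2s}\le Cms/n$, so~\eqref{eq:condition} holds for large $n$. Moreover, $(D/m)k+3\zeta n\le k+\varepsilon n$.

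By Proposition~\ref{prop:interpolation}, the polynomial $Q$ is found in time $p^{O(1)}$, and $Q_f=0$ for every $f$ in the list. Both $r=s(d+1)$ and $\Delta=sD$ are $O(\log n)$, hence less than $p$. Proposition~\ref{prop:roots} now finds the list in time $p^{O(\log^2n)}$.

For general $\balpha$, let $N=\alpha_n+1$, so that $n\le N\le\min\{p,Cn\}$. The word $f(\balpha)$ is a subsequence of $(f(0),\dots,f(N-1))$. If $f$ is in the list, the longer word therefore has a common subsequence with $\by$ of length at least $k+(\varepsilon/C)N$. Apply the first case with $N$ and $\varepsilon/C$, and filter the output.
\end{proof}

\section{Faster Decoding over Arbitrary Fields}

In this section we use no derivatives. This costs some of the decoding radius, but it lets us replace Proposition~\ref{prop:roots} by Lemma~\ref{lem:frobenius}. For high rates we need the following count.

\begin{claim}\label{cl:monomials}
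Let $1\le m\le D$. Among the monomials of total degree at most $D$ in $s$ variables, the fraction with total degree less than $m$ in the first $b$ variables is at most $\binom sb\bigl(\frac{m+s}{D+s}\bigr)^b$.
\end{claim}

\begin{proof}
The map $(e_1,\dots,e_s)\mapsto\{e_1+\dots+e_i+i:i\in[s]\}$ is a bijection from the exponent vectors to the $s$-subsets of $[D+s]$. If $e_1+\dots+e_b<m$, the subset has at least $b$ elements in $[m+s]$. Draw $s$ elements of $[D+s]$ without replacement. Any $b$ specified draws all land in $[m+s]$ with probability at most $\bigl(\frac{m+s}{D+s}\bigr)^b$, and a union bound finishes the proof.
\end{proof}

\faster*

\begin{proof}
(a) Put $\zeta=\varepsilon/4$, $B=\lceil C/\zeta\rceil$ and $\rho=n/k$. Use Example~\ref{ex:simple} with $D=\lfloor\zeta\rho\rfloor$, so that $m=1$ and $\eta=1/(D+1)\le1/(\zeta\rho)$. Choose $R_0\le\zeta$ so small that $2^{B+3}(\zeta\rho)^{-\zeta}\le\rho^{-\zeta/2}$ for all $\rho\ge1/R_0$, and let
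\[
s=\left\lceil\frac{4\log n}{\zeta\log\rho}\right\rceil.
\]
Since $s\le2^s$, the second expression in~\eqref{eq:condition} is at most $Cn\rho^{-\zeta s/2}\le C/n$. Also $s=O(\log n)$, so~\eqref{eq:condition} holds for large $n$. As $Dk+3\zeta n\le\varepsilon n$, Proposition~\ref{prop:interpolation} gives a nonzero $Q$ with $Q_f=0$ for all $f$ in the list. Its degree in each variable is at most $D<q$, so Lemma~\ref{lem:frobenius} applies. Both steps take time $q^{O(s)}$.

(b) Let $H$ be the binary entropy function. Choose an integer $L$ with $1-2/L>R$. Then choose $\beta\in(0,1/2)$ with
\[
\omega:=2^{4H(\beta)}\Bigl(\frac{L-1}{L+1}\Bigr)^{1/2}<1,
\]
and finally $\delta\in(0,1)$ with $(1-2/L)(1-2\delta/\beta)\ge R$. Let $s=O(\log n)$ be the least integer with $2n\omega^s<1$, and put $D=Ls$ and $m=(L-2)s$. We may assume that $|\by|\le2n$, since otherwise the list is empty.

Call a pattern $(P,\bv)$ \emph{dense} if $|P|\ge(1-\beta)s$ and $\bv$ arises from consecutive symbols of $\by$ by at most $\beta s$ deletions. It is determined by $P$, a starting point in $\by$, and a subset of $[2s]$ of size at most $\beta s$. So there are at most $2n\,2^{3H(\beta)s}$ dense patterns.

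We look for $Q$ of total degree at most $D$ in the variables $Y_t=Y_{t,0}$, $0\le t<s$. For each dense pattern, expand $Q$ in the variables $Y_t-v_t$ for $t\in P$ and $Y_t$ for $t\notin P$. We require that every monomial that occurs has degree at least $m$ in the first group. By Claim~\ref{cl:monomials}, the number of conditions divided by the number of unknowns is at most
\[
2n\,2^{3H(\beta)s}\cdot2^{H(\beta)s}\Bigl(\frac{L-1}{L+1}\Bigr)^{s/2}=2n\omega^s<1.
\]
So a nonzero $Q$ exists. There are $\binom{D+s}s=n^{O(1)}$ unknowns, and we find $Q$ in polynomial time. If a dense pattern fits $f(\balpha)$ at $a$, then $X-\alpha_a$ divides $f_t-v_t$ for all $t\in P$, and so $(X-\alpha_a)^m\mid Q_f$.

Suppose that $\ED(f(\balpha),\by)\le\delta n$. A largest alignment leaves at most $\delta n$ symbols of the two words unmatched. Charge each window for its unmatched positions, and for the unmatched symbols of $\by$ between its first and last matches. Each symbol is charged to at most $s$ windows, so at most $\delta n/\beta$ windows are charged more than $\beta s$. In every other window the matches form a dense pattern.

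For large $n$ there are at least $(1-2\delta/\beta)n$ windows of the latter kind. Counted with multiplicity, $Q_f$ thus has at least $m(1-2\delta/\beta)n\ge DRn\ge Dk$ zeros, and so $Q_f=0$. Since $D<q$, Lemma~\ref{lem:frobenius} finds all such $f$ in time $q^{O(\log n)}$.
\end{proof}

\section{Unique Decoding: The Half-Singleton Bound and Full-Length Codes}

A list decoder becomes a unique decoder once the code has large distance. We therefore need to choose increasing evaluation points for which distinct codewords have no long common subsequence. We reveal the points one at a time and track the rank of a linear system, following the strategy of~\cite{CGLZ}. In our setting each point has only a constant number of possible values, far fewer than the degree $k$, so the Schwartz--Zippel bound gives nothing. Claim~\ref{cl:flat} replaces it.

Let $\varepsilon\in(0,1)$, $w=\lceil2^{30/\varepsilon}\rceil$ and $k\le n$, and let $p\ge wn$ be prime. Put $\Omega_i=\{w(i-1),\dots,wi-1\}$ for $i\in[n]$. Order each $\Omega_i$ uniformly at random, independently of the others. For $a\in[w]$, let $\alpha^{(a)}_i$ be the $a$-th element of $\Omega_i$ in this order, and let $\balpha^{(a)}=(\alpha^{(a)}_1,\dots,\alpha^{(a)}_n)$. We call a polynomial \emph{flat} on $\Omega_i$ if it takes some value more than $w^{2/3}$ times there.

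\begin{claim}\label{cl:flat}
A nonconstant $h\in\F_p[X]_{<k}$ is flat on at most $4kw^{-1/3}$ of the intervals $\Omega_i$.
\end{claim}

\begin{proof}
For $0<u<w$, the polynomial $h(X+u)-h(X)$ is nonzero, because $u$ and $\deg h$ are nonzero modulo $p$. It has fewer than $k$ roots. So at most $wk$ pairs $x<x'$ lie in a common interval and satisfy $h(x)=h(x')$. Each interval on which $h$ is flat contains at least $w^{2/3}(w^{2/3}-1)/2\ge w^{4/3}/4$ such pairs.
\end{proof}

\begin{proposition}\label{prop:distance}
Fix $a,b\in[w]$, possibly equal. With probability at least $1-2^{-n}$, all distinct $f,g\in\F_p[X]_{<k}$ satisfy
\[
\LCS\bigl(f(\balpha^{(a)}),g(\balpha^{(b)})\bigr)<2k+\varepsilon n.
\]
\end{proposition}

\begin{proof}
If $f$ or $g$ is constant, the left side is less than $k$. So only nonconstant polynomials can violate the bound.

Call $(i,j)\in[n]^2$ \emph{regular} for a pair $(f,g)$ if $f$ is not flat on $\Omega_i$, $g$ is not flat on $\Omega_j$, and $f-g$ has at most $w^{2/3}$ zeros in $\Omega_i$. This notion does not depend on the random orderings. If $f$ and $g$ are distinct and nonconstant, Claim~\ref{cl:flat} shows that any alignment has at most $8kw^{-1/3}+kw^{-2/3}\le\varepsilon n/2$ irregular matches. So if the bound fails, some alignment of size $\ell=2k+\lceil\varepsilon n/2\rceil$ is \emph{bad}, in the following sense: there is a pair $(f,g)$ such that it aligns $f(\balpha^{(a)})$ and $g(\balpha^{(b)})$, and all its matches are regular for $(f,g)$.

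Fix an alignment $(i_u,j_u)_{u\in[\ell]}$. For $0\le u\le\ell$, define the vector space
\[
K_u=\bigl\{(f,g)\in(\F_p[X]_{<k})^2: f(\alpha^{(a)}_{i_v})=g(\alpha^{(b)}_{j_v})\text{ for all }v\le u\bigr\}.
\]
Say that step $u$ \emph{stalls} if $K_u=K_{u-1}$ and this space contains a pair for which $(i_u,j_u)$ is regular. If the alignment is bad, then every step either stalls or lowers the dimension. Since $\dim K_0=2k$, at least $\lceil\varepsilon n/2\rceil$ steps stall.

Condition on the orderings of all intervals with index less than $\max\{i_u,j_u\}$. This maximum increases strictly with $u$, so the conditioning determines $K_{u-1}$ and the outcomes of all earlier steps. If $K_{u-1}$ contains no pair for which $(i_u,j_u)$ is regular, step $u$ does not stall. Otherwise fix such a pair $(f,g)$. A stall requires $f(\alpha^{(a)}_{i_u})=g(\alpha^{(b)}_{j_u})$, and there are three cases.
\begin{itemize}
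\item[(i)] If $i_u\ne j_u$, one side is already fixed. The other is the value of a polynomial at a uniform point of an interval on which it is not flat.
\item[(ii)] If $i_u=j_u$ and $a=b$, a uniform point of $\Omega_{i_u}$ must be a zero of $f-g$.
\item[(iii)] If $i_u=j_u$ and $a\ne b$, condition also on $\alpha^{(b)}_{i_u}$. Then $\alpha^{(a)}_{i_u}$ is uniform among the other $w-1$ points of $\Omega_{i_u}$, and $f$ is not flat on $\Omega_{i_u}$.
\end{itemize}
In each case the conditional probability of a stall is at most $w^{2/3}/(w-1)\le2w^{-1/3}$.

There are at most $4^n$ alignments and at most $2^n$ sets of $\lceil\varepsilon n/2\rceil$ steps. So a bad alignment exists with probability at most
\[
8^n\bigl(2w^{-1/3}\bigr)^{\varepsilon n/2}\le2^{3n+n/2-5n}\le2^{-n}.\qedhere
\]
\end{proof}

\uniquedec*

\begin{proof}
(a) The vector $\balpha$ has the distribution of $\balpha^{(1)}$. By Proposition~\ref{prop:distance} with $a=b=1$, with probability at least $1-2^{-n}$ all distinct codewords satisfy $\LCS<2k+\varepsilon n\le n-\tau$. The code then corrects $\tau$ errors.

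If $\ED(f(\balpha),\by)\le\tau$, then $|\by|\le2n$ and $\LCS(f(\balpha),\by)\ge2k+\varepsilon n$. Theorem~\ref{thm:capacity} with $C=w$ returns a list that contains $f$. We output its only member whose codeword is within $\tau$ errors of $\by$. If $k\le n^{1-c}$, we obtain the list from Theorem~\ref{thm:faster}(a) instead, applied to $(0,1,\dots,wn-1)$ with $\varepsilon/w$ in place of $\varepsilon$.

(b) Let $n=\lfloor p/w\rfloor$, so that $k\le\varepsilon n$. Let $\bbeta$ be the concatenation of the segments $\balpha^{(1)},\dots,\balpha^{(w)}$, followed by the fewer than $w$ unused elements of $\F_p$. With probability at least $1-w^22^{-n}$, the conclusion of Proposition~\ref{prop:distance} holds for all $a,b\in[w]$.

Consider an alignment of two distinct codewords. Fewer than $2w$ of its matches involve the appended coordinates. Every other match joins a segment $a$ to a segment $b$. Both $a$ and $b$ are nondecreasing along the alignment, so fewer than $2w$ pairs $(a,b)$ occur. For large $p$, the size of the alignment is therefore less than
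\[
2w(2k+\varepsilon n)+2w\le6\varepsilon p+2w\le7\varepsilon p.
\]
So the code corrects $\tau\le(1-7\varepsilon)p$ errors.

If $\ED(f(\bbeta),\by)\le\tau$, then $|\by|\le2p$ and $\LCS(f(\bbeta),\by)\ge7\varepsilon p$. Hence for some $a$,
\[
\LCS(f(\balpha^{(a)}),\by)\ge\frac{7\varepsilon p-w}{w}\ge k+\frac{\varepsilon p}{w}.
\]
The word $f(\balpha^{(a)})$ is a subsequence of $(f(0),\dots,f(p-1))$. So Theorem~\ref{thm:capacity}, or Theorem~\ref{thm:faster}(a) when $k\le p^{1-c}$, applied to $(0,\dots,p-1)$ with parameter $\varepsilon/w$, returns a list that contains $f$. We finish as in~(a).
\end{proof}

\section{Discussion and Future Work}

We showed that RS codes over prime fields, with their points in the natural order, can be list decoded from insertions and deletions up to capacity in quasi-polynomial time. We also showed that a random increasing choice of points gives unique decoding arbitrarily close to the half-Singleton bound.

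At constant rate we do not obtain polynomial time, and this is the main open problem. The interpolation step is already polynomial. The whole loss comes from listing all solutions of an equation in $\Theta(\log n)$ shifts of $f$, a step that makes no further use of the received word. Our bound on the list size is also only quasi-polynomial. The list can have linear size, since for nonconstant $f$ the words of $f(X),f(X+1),\dots,f(X+\tau)$ on $0,\dots,n-1$ share a subsequence of length $n-\tau$. We do not know whether it is always polynomial.

Two further questions concern the evaluation points. Those in Theorem~\ref{thm:unique} are random, and it would be desirable to choose them explicitly. Finally, our decoders rely on neighboring coordinates being related by a fixed affine map. Whether an RS code with an arbitrary ordering can be decoded from a constant fraction of insdel errors in quasi-polynomial time remains open.

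\end{document}
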